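# Exponentially accurate Gaussian reduction for nonparametric regression in exponential families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-Gaussian regression data are often binned, variance stabilized and then treated as Gaussian. Le Cam's theory supports this practice only for fewer than about $\sqrt n$ effective parameters, which for functions of one variable means smoothness above $1/2$. We show that the reduction becomes exponentially accurate if an arbitrarily small fraction of the information is given up. For two analytic families, the first identifiable, $m$ observations from the first can be converted into $\rho m$ observations from the second with total variation error $O(e^{-cm})$, whenever $\rho$ times the Fisher information of the second is smaller than that of the first. This yields a randomized variance stabilizing transformation that matches the whole Gaussian distribution and needs bins of only logarithmic size. That size is necessary. For Poisson data we also determine the best error exponent up to a logarithmic factor. As a consequence, random design regression, density estimation and Gaussian white noise have asymptotically equal minimax risks, constants included, over Besov balls of any smoothness $\alpha>d/p$, in every dimension $d$ and under every $L_r$ loss.

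## 1. Introduction

Much of nonparametric statistics is worked out first for Gaussian noise and then redone, one procedure at a time, for counts, proportions and densities. Brown, Cai and Zhou (2010) proposed a way to avoid this repetition. They bin the data and apply a mean-matching variance stabilizing transformation (VST), with the aim that any good Gaussian method can then be used. Their transformed data are only approximately Gaussian, so the remainder terms must be controlled for each method separately. They do this for two wavelet estimators, with bins of size $n^{1/4}$ when the variance function is quadratic and $n^{1/2}$ otherwise.

A guarantee for all methods at once requires approximation in total variation, and here there is a well-known barrier. A bin of $m$ observations can be matched to a Gaussian observation with error of order $m^{-1/2}$. For $T=n/m$ bins the error is of order $T/\sqrt n$. This is small at the resolution needed for estimation only if the smoothness exceeds $1/2$.

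In this paper we show that the barrier comes from insisting that no information be lost. If the Gaussian variance may be $(1+\varepsilon)/m$ in place of $1/m$, the error drops from $m^{-1/2}$ to $e^{-cm}$. The transformation is randomized. Its conditional density is a contour integral of a likelihood ratio, and in the Poisson case the mean-matching VST is the leading term of its conditional mean.

The result holds for any pair of analytic families, in any fixed dimension (Theorem 1). It has three main consequences.

- Samples of size $m$ from $T$ members of a nonnormal exponential family are equivalent to $T$ Gaussian observations, up to a factor $1+o(1)$ in $m$, if and only if $m/\log T\to\infty$ (Theorem 3). The classical requirement $n\gg T^2$ is replaced by $n\gg T\log T$.
- Regression data can be turned into homoscedastic Gaussian regression data using bins of size $O(\log n)$ (Theorem 4).
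- Minimax risks agree across models, constants included, also in the range of smoothness where Le Cam equivalence fails (Theorems 5 and 6).

Gaussian approximation of nonparametric experiments goes back to Brown and Low (1996) and Nussbaum (1996). Grama and Nussbaum (1998) treated exponential families with smoothness above $1/2$, and Carter (2002) treated multinomial experiments. Brown and Zhang (1998) proved nonequivalence at smoothness $1/2$. Ray and Schmidt-Hieber (2018) found the exact order of the Le Cam distance for densities of smoothness in $(1/2,1]$. Outside equivalence theory, minimax constants have been obtained case by case, as in Efroimovich and Pinsker (1982) and Korostelev and Nussbaum (1999). Zou and Reeves (2026) compare free energies and posteriors with those of Gaussian models.

Several ingredients of our approach are older. The value of additional observations was studied by Mammen (1986) and Low and Zhou (2007). That Fisher information governs conversion with error merely tending to zero is part of Le Cam's theory [Le Cam (1986)]. Mu, Pomatto, Strack and Tamuz (2021) study exact conversion for two-point parameter sets. The inversion formula behind our kernel is classical in unbiased estimation [Kolmogorov (1950)]. The closest work is Lou, Bresler and Pananjady (2025a, 2025b), from which we take the idea of solving for a signed kernel and keeping its positive part. Their general reductions inflate the noise by a factor that grows as the error tolerance decreases. What is new here is exponential accuracy at every rate below the limit set by Fisher information.

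Section 2 introduces the transformation and establishes its optimality. Section 3 applies it to regression in exponential families. Section 4 treats minimax risks over Besov balls. Proofs are in Section 5.

## 2. Distribution-matching variance stabilizing transformation

Write $\|P-Q\|=\sup_A|P(A)-Q(A)|$. A *randomization* is a Markov kernel that does not depend on the unknown parameter. The deficiency $\delta(\mathcal E,\mathcal E')$ is the infimum, over randomizations of $\mathcal E$, of the largest total variation distance to the corresponding law in $\mathcal E'$. Inequalities between matrices refer to the positive definite order.

Let $\{P_\theta:\theta\in\Theta\}$, with $\Theta\subset\mathbb R^k$ open, have positive densities $p_\theta$ on a standard Borel space. We call the family *analytic* if every $\theta_0\in\Theta$ has a complex neighborhood $U$ to which $\theta\mapsto\log(p_\theta/p_{\theta_0})(y)$ extends holomorphically for all $y$, with

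$$
\mathbb E_{\theta_0}\exp\Big\{c\sup_{w\in U}\big|\log(p_w/p_{\theta_0})(Y)\big|\Big\}<\infty\quad\text{for some }c>0 .
$$

Exponential families are analytic in any real analytic parametrization within the interior of the natural parameter space. So are the Cauchy, Student and logistic location families. The Fisher information is denoted by $I_P(\theta)$.

**Theorem 1.** *Let $\{P_\theta\}$ and $\{Q_\theta\}$ be analytic families on $\Theta$, with $\theta\mapsto P_\theta$ one-to-one. Let $K\subset\Theta$ be compact, let $\rho>0$, and suppose that*

$$
\rho\, I_Q(\theta)<I_P(\theta)\qquad\text{for all }\theta\in K .
$$

*Then there are randomizations $H_m$ and constants $c,C,\eta>0$ such that*

$$
\sup_{\theta\in K}\big\|P_\theta^mH_m-Q_\theta^{\lfloor\rho m\rfloor}\big\|\le Ce^{-cm}.
$$

*More generally, let $F$ be any law with $\|F-P_\theta\|\le\eta$ for some $\theta\in K$. Then there is $t(F)\in\Theta$, not depending on $m$, with*

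$$
|t(F)-\theta|\le C\|F-P_\theta\|,\qquad \big\|F^mH_m-Q_{t(F)}^{\lfloor\rho m\rfloor}\big\|\le Ce^{-cm}.
$$

The second assertion says that a small misspecification moves the parameter but leaves the output in the target family. This is what makes the theorem useful for binned data.

**Remark 1.** The rate $\rho$ cannot be improved. If the error tends to zero, comparing Hellinger affinities at $\theta$ and $\theta+v/\sqrt m$ gives $\rho I_Q\le I_P$ in the interior of $K$. Some analyticity is also necessary. For a Bernoulli source the conclusion makes $Q_\theta(A)$ approximable by polynomials at a geometric rate, hence analytic by Bernstein's theorem; compare Nacu and Peres (2005).

Now let $P_\mu$ be a natural exponential family (NEF) with mean $\mu$ and variance $V(\mu)$, and let $G'=V^{-1/2}$. Take $Q_\mu=N(G(\mu),1+\varepsilon)$ and $\rho=1$, and average the outputs. We obtain a randomized statistic $Y^*$ of $m$ observations with

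$$
\sup_{\mu\in K}\Big\|\mathcal L_\mu(Y^*)-N\Big(G(\mu),\frac{1+\varepsilon}{m}\Big)\Big\|\le Ce^{-cm}. \tag{1}
$$

We call $Y^*$ a *distribution-matching VST*. The variance function need not be quadratic.

For a count $N\sim\mathrm{Poisson}(m\lambda)$ the construction is explicit. Let $q_w$ be the density of $N(2\sqrt w,(1+\varepsilon)/m)$, continued to complex $w$. For a small $a>0$ put

$$
\kappa_N(z)=\frac{N!}{2\pi i}\int_{N/m-ia}^{N/m+ia}q_w(z)\,\frac{e^{mw}}{(mw)^N}\,\frac{dw}{w}, \tag{2}
$$

and draw $Y^*$ from the normalized positive part of $\kappa_N$. For $N\asymp m$, Hankel's formula shows that the mean of $\kappa_N$ is, up to an exponentially small term,

$$
\frac{2\,\Gamma(N+1)}{\sqrt m\,\Gamma(N+\frac12)}=2\sqrt{\frac{N+1/4}{m}}+O(m^{-2}).
$$

The leading term is the mean-matching VST. The next theorem shows that (2) is close to the best randomization of any kind.

**Theorem 2.** *Let $\delta(m,\varepsilon)$ be the deficiency of $\{\mathrm{Poisson}(m\lambda)\}$ with respect to $\{N(2\sqrt\lambda,(1+\varepsilon)/m)\}$, for $\lambda\in[1/2,2]$. There are absolute constants $c,C,\varepsilon_0>0$ such that, for $m\ge2$ and $C(\log m/m)^{1/3}\le\varepsilon\le\varepsilon_0$,*

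$$
\exp\{-C\varepsilon^3m\log(1/\varepsilon)\}\le\delta(m,\varepsilon)\le\exp\{-c\varepsilon^3m\}.
$$

*The upper bound is attained by (2), with $a$ a small multiple of $\varepsilon$.*

We turn to many samples. Fix a nonnormal NEF and a nondegenerate compact interval $K$ in the interior of its mean space. In the experiment $\mathcal E(T,m)$ one observes independent samples of size $m$ from $P_{\mu_1},\dots,P_{\mu_T}$, with $\mu\in K^T$. In $\mathcal G(T,m)$ one observes independent $N(G(\mu_j),1/m)$ variables.

**Theorem 3.** *Let $m\to\infty$ and $T=T_m\ge2$.*

*(i) If $m/\log T\to\infty$, there are integers $m'=(1-o(1))m$ such that*

$$
\delta\big(\mathcal E(T,m),\mathcal G(T,m')\big)\to0\quad\text{and}\quad\delta\big(\mathcal G(T,m),\mathcal E(T,m')\big)\to0 .
$$

*(ii) If $m=O(\log T)$, both deficiencies tend to $1$ for every sequence $m'=(1-o(1))m$.*

Part (i) remains true on every subset of $K^T$, whether it is defined by sparsity, low rank, shape or a linear model. It therefore transfers every decision problem with bounded loss on such a set, at the cost of a factor $1+o(1)$ in sample size.

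## 3. Nonparametric regression in exponential families

Suppose that, given design points $t_1,\dots,t_n\in[0,1]$, we observe independent $Y_i\sim P_{f(t_i)}$, where $f$ takes values in $K$. The design is either equispaced, $t_i=i/n$, or an i.i.d. uniform sample. Fix $\varepsilon>0$. The procedure keeps the four steps of Brown, Cai and Zhou (2010).

1. *Binning.* Divide $[0,1]$ into $T$ equal bins, where $m=n/T$ is an integer.
2. *VST.* Put the observations in bin $j$ in random order and apply a distribution-matching VST with output variance $(1+\varepsilon)/m$. Call the result $Y_j^*$. For the random design, use the first $\lfloor m/(1+\varepsilon/2)\rfloor$ observations in the bin, and set $Y_j^*=0$ if there are fewer.
3. *Gaussian regression.* Apply any Gaussian procedure to $Y^*=(Y_1^*,\dots,Y_T^*)$.
4. *Inverse VST.* Clip the estimate to $G(K)$ and apply $G^{-1}$.

### 3.1. Effects of binning and the VST

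Let $\omega_j$ be the oscillation of $f$ on bin $j$, and let $\omega\ge\max_j\omega_j$. For the equispaced design let $\bar f_j$ be the average of the $f(t_i)$ in bin $j$. For a vector $g$ write $\mathcal N_g=\bigotimes_jN(g_j,(1+\varepsilon)/m)$.

**Theorem 4.** *(i) For the random design and $\omega$ sufficiently small, there are constants $g_j$ with $|g_j-G(f(t))|\le C\omega_j$ on bin $j$ such that*

$$
\|\mathcal L(Y^*)-\mathcal N_g\|\le CTe^{-cm}.
$$

*(ii) For the equispaced design and $g_j=G(\bar f_j)$,*

$$
\|\mathcal L(Y^*)-\mathcal N_g\|\le CTe^{-cm}+Cm\Big(\sum_j\omega_j^4\Big)^{1/2}.
$$

*For Poisson data the last term is absent if (2) is applied to the bin totals.*

*(iii) For the equispaced design and every integer $k\ge1$ there is a constant $C_k$ with the following property. Add independent Laplace variables of scale $C_k\omega$ to the $Y_j^*$. The resulting law is within $C_kT\{e^{-cm}+(m\omega)^k\}$ of the law of*

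$$
G(\bar f_j)+e_j+\sqrt{(1+\varepsilon)/m}\;Z_j,\qquad j=1,\dots,T .
$$

*Here all $e_j$ and $Z_j$ are independent, $Z_j\sim N(0,1)$, and $\mathbb P(|e_j|>C_k\omega x)\le2e^{-x}$ for $x>0$.*

**Remark 2.** Let $f$ be Hölder of order $\alpha\le1$ and let $m$ be a large multiple of $\log n$. The errors in (i) and (iii) are then $O(n^{-A})$ for any prescribed $A$, with $k$ chosen accordingly. The Gaussian means differ from $G(f)$ by $n^{-\alpha}$ times a power of $\log n$. This is negligible against the estimation rate $n^{-\alpha/(1+2\alpha)}$ for every $\alpha>0$. The error in (ii) tends to zero for $\alpha>1/4$. None of these statements refers to the method used in step 3.

## 4. Theoretical properties

Theorem 1 works in both directions, so it transfers lower bounds as well as procedures. We show this for functions on the torus $\mathbb T^d=[0,1)^d$.

Let $\{P_\theta\}$ be a one-to-one analytic family on an open interval $\Theta$, with information $I>0$, and let $G'=\sqrt I$. Consider three experiments.

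- *Regression:* $n$ i.i.d. pairs $(X,Y)$, with $X$ uniform on $\mathbb T^d$ and $Y\mid X\sim P_{f(X)}$.
- *White noise:* $dZ=G(f(x))\,dx+n^{-1/2}dW$.
- *Density estimation:* $n$ i.i.d. observations with density $f$. Here $\Theta=(0,\infty)$ and $I(\theta)=1/\theta$.

Let $\mathcal E_n$ and $\mathcal E_n'$ be any two such experiments with the same function $I$.

Let $1\le p,q\le\infty$ and $\alpha>d/p$. Let $|\cdot|_*$ be a seminorm such that $|\cdot|_*+\|\cdot\|_\infty$ is an equivalent norm on the Besov space $B^\alpha_{p,q}(\mathbb T^d)$, and such that $|\chi*f|_*\le\|\chi\|_1|f|_*$ for integrable $\chi$. The usual Hölder, Sobolev and Besov norms defined by derivatives, differences or Fourier multipliers qualify. For $[\theta_-,\theta_+]\subset\Theta$ put

$$
\mathcal F=\{f:\ |f|_*\le M,\ \theta_-\le f\le\theta_+\},
$$

adding the constraint $\int f=1$ if density estimation is one of the two experiments. Assume that $\mathcal F$ contains a constant function satisfying all three inequalities strictly. For $1\le r\le\infty$ write $\alpha_r=\alpha-d(1/p-1/r)_+$.

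**Theorem 5.** *Fix $\tau,\zeta\in(0,1)$ and $A>0$, and let $h=n^{-(1-\zeta)/d}$. There is a randomization of $\mathcal E_n$ that returns a function $f_0$ from a fixed finite subset of $\mathcal F$, together with a data set, and has the following property. For every $f\in\mathcal F$, up to total variation error $Cn^{-A}$, the data set given $f_0$ follows $\mathcal E_n'$ with a parameter $f^*=f^*(f,f_0)\in\mathcal F$ such that*

$$
\|f^*-\tau f_0-(1-\tau)f\|_r\le Ch^{\alpha_r},\qquad 1\le r\le\infty . \tag{3}
$$

The sample size and the function class are the same on both sides. The loss of information is paid for by a slight shrinkage toward the known function $f_0$, which can be undone afterward.

For $s\ge1$ define

$$
\mathcal R(\mathcal E_n)=\inf_{\hat f}\sup_{f\in\mathcal F}\big(\mathbb E_f\|\hat f-f\|_r^s\big)^{1/s}.
$$

**Theorem 6.** *For all $d\ge1$, $1\le p,q,r\le\infty$, $1\le s<\infty$ and $\alpha>d/p$,*

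$$
\mathcal R(\mathcal E_n)/\mathcal R(\mathcal E_n')\to1 .
$$

For Hölder balls the condition is simply $\alpha>0$. The theorem does not require the minimax constant to be known in either model.

### 4.1. Discussion

Theorem 5 is consistent with the known nonequivalence results. With $f^*=f$ it would assert Le Cam equivalence, which fails between density estimation and white noise for Hölder smoothness $\alpha\le1/2$ in dimension one. The function $f^*$ discards detail at scales finer than $h$. Such detail matters for some decision problems, but not for the risks in Theorem 6.

The results have three limitations. The parameter must stay in a compact subset of the interior of its range. For the equispaced design we prove only the reduction to the Gaussian model, not its converse. The bounds of Theorem 2 differ by a factor $\log(1/\varepsilon)$ in the exponent.

## 5. Proofs

We first treat a source of independent Poisson counts, and then reduce Theorem 1 to that case. Constants $c,C>0$ may change from line to line. They do not depend on $m,n,T$ or the unknown parameter. We may assume that $m$ and $n$ are large.

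### 5.1. Proof of preparatory technical results

**Lemma 1.** *Let $\{Q_\lambda\}$ be analytic with densities $q_\lambda$, and let $u$ range over a compact set of parameters. There is $a_0>0$ such that $\ell_{u,w}=\log(q_w/q_u)$ is holomorphic on $|w-u|_\infty<a_0$, and the supremum $B_u$ of its modulus there satisfies $\mathbb E_ue^{4B_u}\le C$. On this polydisc $\int q_w=1$. For small real $v$, uniformly in $u$,*

$$
\log\|q_{u+iv}\|_1=\tfrac12v^{\mathsf T}I_Q(u)v+O(|v|^3),\qquad \mathbb E_u|q_{u+iv}/q_u|^2=1+O(|v|).
$$

*Proof.* Let $B$ be the envelope at $\theta_0$ in the definition of an analytic family. Near $\theta_0$, Cauchy's estimate gives $|\ell_{u,w}|\le C|w-u|B$ and $q_u\le q_{\theta_0}e^{C|u-\theta_0|B}$. A finite covering gives the moment bound.

The identity $\int q_w=1$ follows by analytic continuation. Differentiating it at $w=u$ gives $\mathbb E_u\nabla\ell=0$ and $\mathbb E_u\nabla^2\ell=-I_Q(u)$. Since $\ell_{u,w}$ is real for real $w$,

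$$
\operatorname{Re}\ell_{u,u+iv}=-\tfrac12v^{\mathsf T}(\nabla^2\ell)v+O(B_u|v|^3).
$$

Both expansions follow on exponentiating and taking expectations. ∎

**Proposition 1.** *Let $\{Q_\lambda\}$ be analytic on an open subset of $(0,\infty)^L$, and suppose that $I_Q(\lambda)<\operatorname{diag}(1/\lambda_l)$ on a compact set $K$. Let $N$ have independent $\mathrm{Poisson}(m\lambda_l)$ coordinates. Then some randomization of $N$ has law within $Ce^{-cm}$ of $Q_\lambda^m$ for all $\lambda\in K$.*

*Proof.* Write $q_w^m(y)=\prod_{i\le m}q_w(y_i)$ and

$$
p_w(N)=\prod_l\frac{e^{-mw_l}(mw_l)^{N_l}}{N_l!},\qquad D_x(w)=\sum_l\Big\{w_l-x_l-x_l\log\frac{w_l}{x_l}\Big\}.
$$

If $x=N/m$, then $p_w(N)=p_x(N)e^{-mD_x(w)}$. For bounded $x$, Stirling's formula gives $1/p_x(N)\le Cm^{L/2}$.

Choose $\gamma>0$ and a compact neighborhood $K'$ of $K$ on which $\operatorname{diag}(1/x_l)-I_Q(x)\ge4\gamma\,\mathrm{Id}$. For real $u,v$,

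$$
\operatorname{Re}D_x(u+iv)=D_x(u)-\tfrac12\sum_lx_l\log(1+v_l^2/u_l^2).
$$

Apply Lemma 1 on a slightly larger compact set. For sufficiently small $a$ we get

$$
\|q^m_{u+iv}\|_1\,\big|e^{mD_x(u+iv)}\big|\le e^{mD_x(u)-\gamma m|v|^2} \tag{4}
$$

whenever $x\in K'$, $|u-x|_\infty\le a$ and $|v|_\infty\le a$. We also require that $K'$ contain the $a$-neighborhood of $K$ in the maximum norm. Step 3 imposes one more smallness condition on $a$.

Let $\Gamma_x=x+i[-a,a]^L$. For $x=N/m\in K'$ define

$$
\kappa_N(y)=\int_{\Gamma_x}\frac{q_w^m(y)}{p_w(N)}\prod_l\frac{dw_l}{2\pi i\,w_l}.
$$

This function is real, by conjugation symmetry. We show that it has mass nearly one, is nearly unbiased for $q_\lambda^m$, and is nearly nonnegative.

*Step 1: total mass.* Since $\int q_w^m=1$, the integral $\int\kappa_N$ is a product of $L$ one-dimensional integrals. Close each segment by the arc of $|w_l|=|x_l+ia|$ lying to its left. The closed integral equals $1$, by the residue at zero. On the arc the corresponding factor of $|e^{mD_x(w)}|$ is at most $(1+a^2/x_l^2)^{-mx_l/2}$. Hence

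$$
\Big|\int\kappa_N-1\Big|\le Ce^{-cm}. \tag{5}
$$

*Step 2: bias.* Fix $\lambda\in K$. Put $N_l^\pm=\lfloor m(\lambda_l\pm a/2)\rfloor$ and $x_l^\pm=N_l^\pm/m$. Let $W$ be the set of $N$ with $N_l^-\le N_l<N_l^+$ for all $l$. Then $\mathbb P_\lambda(N\notin W)\le Ce^{-cm}$.

For $N\in W$ and $x=N/m$,

$$
p_\lambda(N)\kappa_N=\int_{\Gamma_x}q_w^m\,e^{m\{D_x(w)-D_x(\lambda)\}}\prod_l\frac{dw_l}{2\pi i\,w_l}.
$$

Move $\Gamma_x$ to $\Gamma_\lambda$, one coordinate at a time. On each connecting piece some $|v_l|$ equals $a$. There each $u_l$ lies between $x_l$ and $\lambda_l$, so $D_x(u)\le D_x(\lambda)$. By (4), the move costs at most $Ce^{-\gamma a^2m}$ in $L_1$. The set $W$ has $O(m^L)$ elements, so the total cost is exponentially small.

On the common contour the sum over $W$ is a product of geometric series. It equals

$$
\int_{\Gamma_\lambda}q_w^m\prod_l\frac{A_l^-(w_l)-A_l^+(w_l)}{w_l-\lambda_l}\,\frac{dw_l}{2\pi i},\qquad A_l^\pm(w)=e^{m(w-\lambda_l)}\Big(\frac{\lambda_l}{w}\Big)^{N_l^\pm}.
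$$

Consider one coordinate and drop its index. Let $\Gamma^+$ and $\Gamma^-$ be the right and left parts of the boundary of the rectangle $[x^-,x^+]+i[-a,a]$, both running from $\lambda-ia$ to $\lambda+ia$. Since $A^\pm(\lambda)=1$, Cauchy's formula gives, for holomorphic $g$,

$$
\int_{\lambda-ia}^{\lambda+ia}g\,\frac{A^--A^+}{w-\lambda}\frac{dw}{2\pi i}
=g(\lambda)+\int_{\Gamma^-}\frac{gA^-}{w-\lambda}\frac{dw}{2\pi i}-\int_{\Gamma^+}\frac{gA^+}{w-\lambda}\frac{dw}{2\pi i}.
$$

Applying this in every coordinate gives $q_\lambda^m$ and $3^L-1$ remainders.

To bound a remainder, use (4) with $x_l=x_l^\pm$ in the coordinates integrated over $\Gamma^\pm$, and with $x_l=\lambda_l$ in the others. The integrand has $L_1$ norm at most $C\exp[m\{D_x(u)-D_x(\lambda)-\gamma|v|^2\}]$. Each coordinate contributes a nonpositive amount to the expression in braces. An integrated coordinate contributes at most $-\gamma a^2$ on a horizontal side, and at most $-ca^2$ on the vertical side, where $u_l=x_l$. Therefore

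$$
\Big\|\sum_{N\in W}p_\lambda(N)\kappa_N-q_\lambda^m\Big\|_1\le Ce^{-cm}. \tag{6}
$$

*Step 3: positivity.* Fix $x=N/m\in K'$ and put $\Phi(w)=D_x(w)+m^{-1}\sum_i\ell_{x,w}(y_i)$. Then

$$
\kappa_N(y)=\frac{q_x^m(y)}{p_x(N)}\int_{\Gamma_x}e^{m\Phi(w)}\prod_l\frac{dw_l}{2\pi i\,w_l}. \tag{7}
$$

Let $C_1=1+\sup_{x\in K'}\mathbb E_xB_x$. Call $y$ *good* if

$$
m^{-1}\sum_iB_x(y_i)\le C_1,\qquad \nabla^2\Phi(x)\ge3\gamma\,\mathrm{Id},\qquad|\nabla\Phi(x)|\le\eta .
$$

For every fixed $\eta>0$, Lemma 1 and Chernoff's inequality show that the bad set has $Q_x^m$-probability at most $Ce^{-c_\eta m}$.

For good $y$, the third derivatives of $\Phi$ near $x$ are bounded independently of $a$ and $\eta$. We may thus fix $a$ so small that $\operatorname{Re}\nabla^2\Phi(u+iv)\ge2\gamma\,\mathrm{Id}$ for $|u-x|_\infty,|v|_\infty\le a$. As $\Phi$ is real at real points, in this region

$$
\operatorname{Re}\Phi(u+iv)\le\Phi(u)-\gamma|v|^2. \tag{8}
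$$

For small $\eta$, strong convexity gives a real critical point $u^*$ with $|u^*-x|\le C\eta$. Move the contour in (7) to $\Gamma_{u^*}$. By (8), on the connecting pieces $\operatorname{Re}\Phi\le\Phi(u^*)+C\eta^2-\gamma a^2$. Fix $\eta$ so that $C\eta^2\le\gamma a^2/2$.

On $\Gamma_{u^*}$ substitute $v=z/\sqrt m$. The exponent becomes

$$
m\Phi(u^*)-\tfrac12z^{\mathsf T}\nabla^2\Phi(u^*)z+O(|z|^3/\sqrt m),
$$

and (8) supplies the dominating function $e^{-\gamma|z|^2}$. Uniformly over $x$ and good $y$, the integral in (7) therefore equals

$$
\frac{e^{m\Phi(u^*)}\,(1+o(1))}{(2\pi m)^{L/2}\,\{\det\nabla^2\Phi(u^*)\}^{1/2}\prod_lu_l^*}.
$$

It is real, so it is positive for large $m$.

It follows that the negative part of $\kappa_N$ satisfies

$$
\int\kappa_N^-\le Cm^{L/2}\sup_{|v|_\infty\le a}\big|e^{mD_x(x+iv)}\big|\int_{\rm bad}|q^m_{x+iv}| .
$$

For $|v|\ge v_0$, the expression under the supremum is at most $e^{-\gamma v_0^2m}$ by (4). For $|v|<v_0$, use $|e^{mD_x(x+iv)}|\le1$, the Cauchy–Schwarz inequality and Lemma 1 to bound it by $Ce^{-c_\eta m/2+Cv_0m}$. A small $v_0$ gives

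$$
\int\kappa_N^-\le Ce^{-cm}. \tag{9}
$$

Given $N$ with $N/m\in K'$, sample from $\kappa_N^+/\int\kappa_N^+$. Otherwise return a fixed point. By (5) and (9), the sampling density is within $Ce^{-cm}$ of $\kappa_N$ in $L_1$. Now (6) proves the proposition. ∎

### 5.2. Proof of Theorem 1

Choose $0<b'<b<1/\rho$ with $I_Q<b'I_P$ on $K$.

*Discretization.* Take an increasing sequence of finite partitions that generates the $\sigma$-field of the source. The score of the cell label is the conditional expectation of the original score. Its information therefore increases to $I_P$, by martingale convergence, and uniformly on $K$, by Dini's theorem. For a fine enough partition, the vector $\pi(\theta)$ of cell probabilities has information $J$ with $I_Q<b'J$ on $K$.

In particular $\pi$ is an immersion, so it separates all sufficiently close pairs of points in $K$. The remaining pairs form a compact set. By identifiability, a further refinement separates them too. We merge null cells into other cells, so that all $\pi_l(\theta)$ are positive.

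*Projection onto the model.* For $x$ near $\pi(K)$, define $t(x)$ as the nearby solution $\theta$ of

$$
\sum_l\{x_l-\pi_l(\theta)\}\nabla\log\pi_l(\theta)=0 .
$$

At $x=\pi(\theta)$ the derivative of the left side in $\theta$ is $-J(\theta)$. The implicit function theorem gives local analytic solutions. They agree on a small neighborhood of $\pi(K)$, because $\pi$ is one-to-one on the compact set $K$.

We have $t(\pi(\theta))=\theta$. At that point $t'=J^{-1}\pi'^{\mathsf T}\Delta$, where $\Delta=\operatorname{diag}(1/\pi_l)$ and $J=\pi'^{\mathsf T}\Delta\pi'$. The matrix $\Delta^{1/2}\pi'J^{-1}\pi'^{\mathsf T}\Delta^{1/2}$ is an orthogonal projection. Hence

$$
t'^{\mathsf T}I_Q\,t'\le b'\,t'^{\mathsf T}J\,t'\le b'\Delta .
$$

So the analytic family $\lambda\mapsto Q_{t(\lambda/b)}$ has information at most $(b'/b)\operatorname{diag}(1/\lambda_l)$ on $b\pi(K)$. By continuity it satisfies the hypothesis of Proposition 1 on a compact neighborhood of that set.

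*Poissonization.* Put $m'=\lfloor\rho m\rfloor$ and draw an independent $N_0\sim\mathrm{Poisson}(bm')$. Since $b\rho<1$, we have $N_0\le m$ except with probability $Ce^{-cm}$. Among the first $N_0$ terms of an infinite sample from $F$, the cell counts are independent Poisson variables with means $m'b\,\pi_l(F)$. Apply Proposition 1 to these counts, and set $t(F)=t(\pi(F))$. The bound on $|t(F)-\theta|$ holds because $t$ has bounded derivative near $\pi(K)$. ∎

Note that $H_m$ uses the observations only through their cell labels.

### 5.3. Proof of Theorem 2

Here all constants are absolute. Write $\sigma^2=1+\varepsilon$.

*Upper bound.* Follow the proof of Proposition 1 with $L=1$, replacing $q_w^m$ by the density $q_w$ in (2). We have

$$
\|q_{u+iv}\|_1=\exp\{2m(\operatorname{Im}\sqrt{u+iv})^2/\sigma^2\}\le\exp\{mv^2/(2\sigma^2u)\}.
$$

Thus (4) holds with $\gamma\asymp\varepsilon$ and $a=c_1\varepsilon$, for small $c_1$. Steps 1 and 2 then have errors at most $m^Ce^{-c\varepsilon^3m}$.

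In Step 3 put $\xi=z-2\sqrt x$. Then $\Phi(x)=0$ and

$$
\Phi'(x)=\frac{\xi}{\sigma^2\sqrt x},\qquad\Phi''(w)=\frac{x}{w^2}-\frac{z}{2\sigma^2w^{3/2}} .
$$

For $|\xi|,|u-x|,|v|\le a$ and small $c_1$, we have $\operatorname{Re}\Phi''(u+iv)\asymp\varepsilon$ and $|\Phi'''|\le C$. There are three ranges of $\xi$.

- If $|\xi|\le c_2\varepsilon^2$, the critical point is within $Cc_2\varepsilon$ of $x$. For small $c_2$ the connecting pieces have $\operatorname{Re}\Phi\le\Phi(u^*)-c\varepsilon^3$. Laplace's approximation has relative error $O((\varepsilon^3m)^{-1/2})$. Hence $\kappa_N(z)>0$.
- If $c_2\varepsilon^2<|\xi|\le a$, shift the contour by $c_3\varepsilon$ in the direction in which $\Phi$ decreases. For small $c_3$ we have $\operatorname{Re}\Phi\le-c\varepsilon^3$ on the new contour and on the connecting pieces. Hence $|\kappa_N(z)|\le C\sqrt m\,e^{-c\varepsilon^3m}q_x(z)$.
- The function $|q_{x+iv}|/\|q_{x+iv}\|_1$ is a normal density with mean $2\sqrt x+O(a^2)$ and variance $\sigma^2/m$. By (4), the range $|\xi|>a$ contributes at most $C\sqrt m\,e^{-c\varepsilon^2m}$ to $\int|\kappa_N|$.

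So $\int\kappa_N^-\le m^Ce^{-c\varepsilon^3m}$. The condition $\varepsilon^3m\ge C\log m$ absorbs the powers of $m$.

*Lower bound.* Let $H$ be a randomization with error $\delta$. Put $A=[2-1/m,2+1/m]$ and $S=N-m$. Define the entire functions

$$
\Psi(u)=\mathbb E_{\lambda=1}\{e^{uS}H(A\mid N)\},\qquad\tilde\Psi(u)=e^{m(e^u-1-u)}\int_Aq_{e^u}(z)\,dz .
$$

Both are at most $Ce^{Cm|u|^2}$ in modulus for $|u|\le1/2$. For real $u$ in this range, exponential tilting gives $|\Psi-\tilde\Psi|\le\delta e^{mu^2}$. Also $\tilde\Psi(0)\asymp m^{-1/2}$, and

$$
\tilde\Psi(u)=\tilde\Psi(0)\,e^{m\varphi(u)}\{1+O(|u|)\},\qquad\varphi(u)=e^u-1-u-\frac{2(e^{u/2}-1)^2}{\sigma^2}.
$$

For $|u|\le12\varepsilon$ we have $\varphi(u)=\varepsilon u^2/2-u^3/12+O(\varepsilon^4)$. Take $u_0=3\varepsilon$. Then $\varphi(u_0)=\frac94\varepsilon^3+O(\varepsilon^4)$ and $\varphi(2u_0)=O(\varepsilon^4)$. Writing $\Psi_j,\tilde\Psi_j$ for Taylor coefficients at zero, we obtain

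$$
\sum_{j\ge1}(2^j-2)u_0^j\tilde\Psi_j=\tilde\Psi(2u_0)-2\tilde\Psi(u_0)+\tilde\Psi(0)\le-\tilde\Psi(0). \tag{10}
$$

On the other hand, $\{\sum_{j=1}^k(u_0S)^j/j!\}^2=\sum_{j=1}^{2k}b_j(u_0S)^j/j!$, where $0\le b_j\le2^j$ and $b_j=2^j-2$ for $j\le k$. Since this is a square,

$$
\sum_{j=1}^{2k}b_ju_0^j\Psi_j\ge0. \tag{11}
$$

Cauchy's estimate gives $|\tilde\Psi_j|\le C\tilde\Psi(0)e^{C\varepsilon^3m}(4u_0)^{-j}$. Take $k=\lceil C_2\varepsilon^3m\rceil$ with $C_2$ large, so that $\sum_{j>k}(2u_0)^j|\tilde\Psi_j|\le\tilde\Psi(0)/2$. Then (10) and (11) imply

$$
\sum_{j\le2k}(2u_0)^j|\Psi_j-\tilde\Psi_j|\ge cm^{-1/2}. \tag{12}
$$

Let $R=\sqrt{k/m}\asymp\varepsilon^{3/2}$. The difference $\Psi-\tilde\Psi$ is bounded by $e^{Ck}$ on $|u|\le R$, and by $\delta e^{Ck}$ on the real diameter. The two-constants theorem on each half-disc bounds it by $\delta^ce^{Ck}$ on $|u|\le R/2$. By Cauchy's estimate, the left side of (12) is at most $\delta^c(C/\varepsilon)^k$. Since $k\ge\log m$, we conclude that $\delta\ge\varepsilon^{Ck}$. ∎

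### 5.4. Proof of Theorem 3

(i) The families $P_\mu$ and $N(G(\mu),1)$ have the same information. For fixed $\rho<1$, apply Theorem 1 to each of the $T$ coordinates, in either direction. A Gaussian sample can be regenerated from its mean by sufficiency. The total error is at most $CTe^{-cm}\to0$. Now let $\rho\uparrow1$ sufficiently slowly.

(ii) Let $\psi$ be the cumulant function. Since the family is not normal, $\psi'''(\vartheta)\ne0$ at some natural parameter $\vartheta$ whose mean is interior to $K$. The Kullback–Leibler divergences between the laws at $\vartheta$ and $\vartheta+u$, in the NEF and in the Gaussian family, are respectively

$$
\tfrac12\psi''u^2+\tfrac16\psi'''u^3+O(u^4)\quad\text{and}\quad\tfrac12\psi''u^2+\tfrac14\psi'''u^3+O(u^4).
$$

Whichever family is the source, we can choose the sign of a small $u$ so that its divergence $D_1$ is smaller than the divergence $D_2$ of the target. As $m=O(\log T)$, we can also ensure that $e^{mD_2}\le T$.

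Fix $D_1<R_1<R<R_2<D_2$. Give one of the first $\lfloor e^{Rm}\rfloor$ coordinates, chosen uniformly, the parameter $\vartheta$, and give all other coordinates $\vartheta+u$. The task is to find the exceptional coordinate. Let $\Lambda_j$ be the likelihood ratio of $\vartheta$ against $\vartheta+u$ in coordinate $j$.

In the target, the exceptional $\Lambda_j$ exceeds $e^{R_2m}$ with probability tending to one. By Markov's inequality, some other candidate does so with probability at most $e^{(R-R_2)m}$. The task can thus be solved with probability tending to one.

In the source, change measure to the law under which all parameters equal $\vartheta+u$. This bounds the success probability of any rule by

$$
\mathbb P_\vartheta(\Lambda_1>e^{R_1m})+e^{R_1m}/\lfloor e^{Rm}\rfloor\to0 .
$$

Hence the deficiency tends to $1$. ∎

### 5.5. Proof of Theorem 4

(i) Every bin contains enough observations except with probability $CTe^{-cm}$. Extend the sample to an infinite one. The successive responses in bin $j$ are then i.i.d., and they are independent across bins. Their law is a mixture $F_j$ with $\|F_j-P_{f(t)}\|\le C\omega_j$ for $t$ in the bin. Apply the second assertion of Theorem 1 with $Q_\mu=N(G(\mu),1+\varepsilon)$ and $1+\varepsilon/2<\rho<1+\varepsilon$, and average $m$ of the outputs.

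(ii) We may assume that every $m\omega_j^2$ is small. Fix a bin and put $\mu=\bar f_j$. The likelihood ratio of its data with respect to $P_\mu^m$ is $\prod_i(1+U_i)$. The $U_i$ are independent and centered, and

$$
U_i=\{f(t_i)-\mu\}(Y_i-\mu)/V(\mu)+O_{L_2}(\omega_j^2).
$$

Random ordering averages this ratio over permutations. The sum of the linear terms then vanishes, because $\sum_i\{f(t_i)-\mu\}=0$. Products of two or more distinct $U_i$ are orthogonal, and their sum has $L_2$ norm $O(m\omega_j^2)$. The permuted data thus have $\chi^2$ divergence $O(m^2\omega_j^4)$ from $P_\mu^m$.

Sum the Kullback–Leibler divergences over bins, and apply Pinsker's inequality and (1). For Poisson data the bin total is exactly $\mathrm{Poisson}(m\bar f_j)$, so no such comparison is needed.

(iii) We may assume that $m\omega$ is small. Let $\pi$ be the vector of cell probabilities of $P_\mu$ from Section 5.2. The cell probabilities of $Y_i$ are $\pi+C_0\omega u_i$, with $u_i$ in $\mathcal U=\{u:\sum_lu_l=0,\ |u|_1\le1\}$.

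Let $S_l$ be the average of $u_{i_1}\otimes\dots\otimes u_{i_l}$ over distinct indices, with $S_0=1$. The vectors $(u^{\otimes l})_{l<k}$, $u\in\mathcal U$, span the finite-dimensional space of symmetric tensors of orders below $k$ over the span of $\mathcal U$. Hence there is a finitely supported signed measure $\nu$ on $\mathcal U$, with total variation bounded in terms of $k$, such that $\int u^{\otimes l}d\nu=S_l$ for $l<k$.

Expand in powers of $\omega$ both the law of the permuted cell labels and $\int(\pi+C_0\omega u)^{\otimes m}d\nu(u)$. The terms of degree below $k$ agree. Those of degree $l$ have total variation $O\big(\binom ml(C_0\omega)^l\big)$. By Theorem 1, the law of $Y_j^*$ is therefore within $O\{e^{-cm}+(m\omega)^k\}$ of

$$
\int N\big(G(\mu)+\Delta(u),(1+\varepsilon)/m\big)\,d\nu(u),\qquad|\Delta(u)|\le C\omega .
$$

Let $p$ be the Laplace density of scale $C_k\omega$. Then $p(z-\Delta(u))/p(z)=1+O(1/C_k)$ uniformly in $z$ and $u$. For large $C_k$, the function $\int p(z-\Delta(u))\,d\nu(u)$ lies between $0$ and $2p(z)$, and it integrates to one. Take it as the density of $e_j$, and sum the errors over bins. ∎

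### 5.6. Proofs of Theorems 5 and 6

Divide $\mathbb T^d$ into $T=J^d$ equal cubes, where $J\asymp n^{(1-\zeta/2)/d}$ is a power of two. Then $m=n/T$ and $Jh$ both grow as powers of $n$. Fix an integer $D\ge\alpha$ with $\sqrt n\,(Jh)^{-D-1}=O(n^{-A})$.

Let $f_j$ be the restriction of $f$ to cube $j$, rescaled to $[0,1]^d$. Let $E_j$ be its uniform distance from the polynomials of degree at most $D$.

**Lemma 2.** *Uniformly over $f\in\mathcal F$, $\|(E_j)\|_{\ell_p}\le CJ^{-(\alpha-d/p)}$.*

*Proof.* Expand $f$ in compactly supported wavelets of class $C^{D+1}$, normalized in the supremum norm. The coefficients at level $i$ have $\ell_p$ norm $O(2^{-i(\alpha-d/p)})$ [Meyer (1992)]. If $2^i\ge J$, this bounds the contribution of level $i$ to $\|(E_j)\|_{\ell_p}$.

If $2^i<J$, Taylor's theorem gains a factor $(2^i/J)^{D+1}$, while each wavelet meets $O((J/2^i)^d)$ cubes. The contribution is then $O\{(2^i/J)^{D+1-\alpha}J^{-(\alpha-d/p)}\}$. Sum over $i$. ∎

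For a function $g$ on $[0,1]^d$, let $R_g$ be the law of one unit of data, defined according to the experiment as

- one regression pair with regression function $g$;
- white noise with drift $G(g)$ and unit noise level;
- a Poisson process with intensity $g$, in the case of density estimation.

Fix $\varepsilon>0$. Up to error $CTe^{-cm}$, the data of $\mathcal E_n$ yield $\lfloor(1-\varepsilon)m\rfloor$ independent copies of $R_{f_j}$ in each cube. Conversely, they can be produced from $\lceil(1+\varepsilon)m\rceil$ such copies per cube. For regression this follows from concentration of the cube counts, and for white noise from sufficiency. For densities it follows from Poissonization, thinning and superposition. The same holds for $\mathcal E_n'$, with unit laws $R_g'$.

For functions with values in a compact subinterval of $\Theta$, the Hellinger distance between $R_g$ and $R_{\tilde g}$ is at most $C\|g-\tilde g\|_\infty$.

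Let $g_\beta$ be the polynomial of degree at most $D$ with coefficients $\beta$ in an orthonormal basis. On the open set where $g_\beta$ takes values in $\Theta$, the family $\{R_{g_\beta}\}$ is one-to-one and has information form $v\mapsto\int I(g_\beta)g_v^2$. It is also analytic. For regression this follows from Lemma 1. For the Poisson process the envelope is at most a constant times one plus the number of points. For white noise the log likelihood ratio is a power series with Gaussian coefficients whose $L_2$ norms grow at most geometrically, so its envelope on a small polydisc has Gaussian tails.

*Proof of Theorem 5.* Take $\varepsilon$ small in terms of $\tau$. Then take $\eta$ so small that the $5\eta$-neighborhood of $[\theta_-,\theta_+]$ has closure in $\Theta$, and that $I$ varies there by a factor at most $1+\varepsilon$ over distances up to $5\eta$.

*Step 1: localization.* The class $\mathcal F$ is totally bounded in the supremum norm. By mollifying and mixing with the interior constant function, we obtain a finite $\eta/4$-net of smooth functions $f_0\in\mathcal F$ with $|f_0|_*<M$ and $\theta_-<f_0<\theta_+$.

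Reserve $\lfloor\varepsilon m\rfloor$ copies in each cube. Apply Theorem 1 to them, with the family of constant $g$ as source, $N(\theta,1)$ as target, and a small $\rho$. By equicontinuity, the averaged outputs estimate $f$ uniformly within $\eta/4$, except with probability $CTe^{-cm}$. The nearest point $f_0$ of the net then satisfies $\|f-f_0\|_\infty\le\eta$. We condition on such an $f_0$; the remaining copies are independent of it. For any other $f_0$, set $f^*=\tau f_0+(1-\tau)f$.

Round the value of $f_0$ at the center of cube $j$ to a point $c_j$ of a fixed $\eta$-grid in $[\theta_-,\theta_+]$. Then $|f-c_j|\le3\eta$ on that cube. Put $w_j=I(c_j)$ and $K_j=\{\beta:\|g_\beta-c_j\|_\infty\le5\eta\}$.

On $K_j$, Theorem 1 applies in both directions between $\{R_{g_\beta}\}$ and $\{N(\beta,w_j^{-1}\mathrm{Id})\}$, with $\rho=1/(1+2\varepsilon)$. It applies likewise to $\{R'_{g_\beta}\}$. Only finitely many different sets $K_j$ occur, so the constants are uniform.

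*Step 2: passage to a linear Gaussian model.* By the second assertion of Theorem 1, cube $j$ yields a $N(\beta_j,(m_1w_j)^{-1}\mathrm{Id})$ vector, with $m_1=(1-O(\varepsilon))m$ and $\|g_{\beta_j}-f_j\|_\infty\le CE_j$. Add independent Gaussian noise orthogonal to the piecewise polynomials. We obtain

$$
dZ=g(x)\,dx+\{Tm_1w(x)\}^{-1/2}dW, \tag{13}
$$

where $g$ is assembled from the $g_{\beta_j}$, and $w=w_j$ on cube $j$. Lemma 2 gives

$$
\|g-f\|_r\le CJ^{-\alpha_r}. \tag{14}
$$

*Step 3: return to the class.* Choose a compactly supported $C^\infty$ function $\chi$ with $\int\chi=1$ and vanishing moments of orders $1,\dots,D$. Its $L_1$ norm can be made arbitrarily close to one: start with a narrow probability density, and remove its small moments using fixed test functions dual to the monomials. We require $\|\chi\|_1\le1+\varepsilon$, and also

$$
\tau|f_0|_*+(1-\tau)\|\chi\|_1M<M
$$

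for every $f_0$ in the net. With $\chi_h=h^{-d}\chi(\cdot/h)$, set

$$
f^*=\tau f_0+(1-\tau)\Big\{\chi_h*g+\Big(1-\int g\Big)\phi\Big\}.
$$

Here $\phi=0$ unless the constraint $\int f=1$ is imposed. In that case $\phi$ is $1/I(f_0)$ normalized to have integral one.

The embedding $B^\alpha_{p,q}\subset B^{\alpha_r}_{r,\infty}$ gives $\|\chi_h*f-f\|_r\le Ch^{\alpha_r}$. Together with (14), this proves (3). Moreover,

$$
|\chi_h*(g-f)|_*\le Ch^{-\alpha}\|g-f\|_p\le C(Jh)^{-\alpha}\to0,
$$

and the term involving $\phi$ tends to zero in the same seminorm. Hence $|f^*|_*\le M$ for large $n$. The range constraint follows from (3) with $r=\infty$, and the integral constraint holds by construction. So $f^*\in\mathcal F$.

The map $g\mapsto f^*$ is affine and known. Its linear part $S$ has norm at most $s_0=(1-\tau)(1+O(\varepsilon))$ on $L_2(w\,dx)$. Indeed, $w$ varies by a factor at most $1+\varepsilon$ over distances $O(h)$. Also, when $\phi\ne0$, the map $g\mapsto g-\phi\int g$ is an orthogonal projection in $L_2(I(f_0)\,dx)$.

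Apply the affine map to (13), and add independent Gaussian noise with covariance $(s_0^2\,\mathrm{Id}-SS^*)/(Tm_1)$ on $L_2(w\,dx)$. The result is (13) with drift $f^*$, and with $m_1/s_0^2$ in place of $m_1$.

*Step 4: passage to $\mathcal E_n'$.* The derivatives of $f^*$ of order $D+1$ are $O(h^{-D-1})$. So each $f_j^*$ is uniformly within $C(Jh)^{-D-1}$ of a polynomial whose coefficients lie in $K_j$. Replacing the $f_j^*$ by these polynomials changes the Gaussian law, and the joint law of the target copies, by $O(\sqrt n\,(Jh)^{-D-1})=O(n^{-A})$.

Theorem 1 now converts the Gaussian data into $(1-O(\varepsilon))(1-\tau)^{-2}m$ copies of $R'_{f_j^*}$ in each cube. For $\varepsilon$ small in terms of $\tau$, this exceeds $\lceil(1+\varepsilon)m\rceil$. These copies produce the data of $\mathcal E_n'$ with parameter $f^*$. The total error is $O(n^{-A}+Te^{-cm})=O(n^{-A})$. ∎

*Proof of Theorem 6.* In each experiment the Kullback–Leibler divergence between $f$ and $\tilde f$ is at most $Cn\|f-\tilde f\|_2^2$. Perturb the interior constant function by small multiples of smooth bumps with mean zero and width $b$.

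If $r\ge p$, use a single bump of height $b^{\alpha-d/p}$, with $nb^{2(\alpha-d/p)+d}\asymp1$. If $r<p$, use about $b^{-d}$ disjoint bumps of height $b^\alpha$ and arbitrary signs, with $nb^{2\alpha+d}\asymp1$. The two-point bound and Assouad's lemma, respectively, give a risk of order at least $b^{\alpha_r}$ [Tsybakov (2009), Chapter 2]. In both cases

$$
\min\{\mathcal R(\mathcal E_n),\mathcal R(\mathcal E_n')\}\ge c\,n^{-\alpha_r/\{2(\alpha-d/p)+d\}}.
$$

Since $\alpha>d/p$, we can choose $\zeta$ small and $A$ large so that $h^{\alpha_r}+n^{-A/s}$ is of smaller order than this bound.

Let $\hat f'$ be any estimator in $\mathcal E_n'$, clipped to $[\theta_-,\theta_+]$. Apply it to the data produced by Theorem 5, and put $\hat f=(\hat f'-\tau f_0)/(1-\tau)$. This estimator is bounded. Since $f^*\in\mathcal F$, inequality (3) gives

$$
\mathcal R(\mathcal E_n)\le\frac{\mathcal R(\mathcal E_n')}{1-\tau}+C(h^{\alpha_r}+n^{-A/s})=\frac{1+o(1)}{1-\tau}\,\mathcal R(\mathcal E_n').
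$$

Let $\tau\downarrow0$, and then exchange the two experiments. ∎
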